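\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.05in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\sC}{\mathcal C}
\newcommand{\sD}{\mathcal D}
\newcommand{\sO}{\mathcal O}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}
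\numberwithin{equation}{section}

\title[Ruled divisors in multiples of a polarization]{On ruled divisors in the multiples of a polarization on IHS manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every polarized irreducible holomorphic symplectic (IHS) manifold $(X,H)$ of $K3^{[n]}$ or generalized Kummer type contains infinitely many prime uniruled divisors linearly equivalent to multiples of $H$. There is no condition on the Picard number or on the field of definition. This settles, for these types, the strong form of a conjecture of Beri, Mongardi and Pacienza. The same holds in every deformation class with $b_2\geq5$, except possibly when $b_2$ is even and $X$ is defined over $\Qb$ with Picard number two. The curves are obtained by lifting trees of rational curves from reductions modulo $p$, including supersingular ones.
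\end{abstract}
\maketitle

\section{Introduction}

A \emph{ruled divisor} is a prime divisor covered by rational curves. Polarizations are assumed primitive. The following conjecture extends a well-known one on $K3$ surfaces \cite[Chapter 13, Conjecture 0.2]{Huy16}.

\begin{conjecture}[{\cite[Conjecture 1.2]{BMP}}]\label{conj}
A polarized complex IHS manifold $(X,H)$ contains infinitely many ruled divisors, each linearly equivalent to a multiple of $H$.
\end{conjecture}

Chen, Gounelas and Liedtke \cite{CGL}, building on \cite{BHT,LL}, proved that every complex projective $K3$ surface contains infinitely many rational curves, without prescribing their classes. For manifolds of $K3^{[n]}$ and generalized Kummer type, ample uniruled divisors were constructed in \cite{CMP,MP}, and infinitely many were found in \cite{MP} when $X$ is very general or has infinite birational automorphism group. For these two types, Beri, Mongardi and Pacienza \cite[Theorem 1.4]{BMP} consider the weak form of the conjecture, in which the divisors are only required to be ample. They obtain it when $X$ is not defined over $\Qb$, and when its Picard number $\rho(X)$ is neither one nor maximal.

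Our main result removes these restrictions and gives the strong form.

\begin{theorem}\label{thm:main}
Conjecture \ref{conj} holds for every polarized $K3$ surface and every polarized IHS manifold of $K3^{[n]}$ or generalized Kummer type.
\end{theorem}

In dimension at least four these types have $b_2=23$ and $b_2=7$, so this is a special case of the following.

\begin{theorem}\label{thm:general}
Let $X$ be a projective IHS manifold with $b_2(X)\geq5$.
\begin{itemize}
\item[(1)] $X$ contains infinitely many ruled divisors.
\item[(2)] Conjecture \ref{conj} holds for every polarization of $X$, except possibly when all of the following hold: $\dim X\geq4$, $b_2(X)$ is even, $\rho(X)=2$, and $X$ is defined over $\Qb$.
\end{itemize}
\end{theorem}

\begin{remark}
We do not settle the exceptional case of item (2). Among the known types it concerns only OG6 and OG10. Our proof does cover it when $X$ has infinitely many reductions $Y$ with $2<\rho(Y)<b_2(X)$. No IHS manifold with $b_2\leq4$ is known.
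\end{remark}

The input in characteristic zero is an existence theorem. For the two series it is \cite[Proposition 2.1]{MP}, with $L=H_2(X,\Z)$. Let $q$ be the Beauville--Bogomolov--Fujiki form. We use it to view curve classes as elements of $H^2(X,\Q)$.

\begin{theorem}\label{thm:classes}
Fix a connected component of the moduli space of marked IHS manifolds with $b_2\geq5$. Let $S$ be the set of classes of curves ruling a divisor on some member, and let $L$ be the group generated by $S$. Then $L$ has rank $b_2$, and there is $q_0>0$ such that every primitive $a\in L$ with $q(a)\geq q_0$ belongs to $S$.
\end{theorem}

For unknown deformation types, the non-emptiness of $S$ rests on the recent proof of the SYZ conjecture \cite{EM,OAI}. It is not used anywhere else, and the known types do not need it.

Theorem \ref{thm:general} is proven over $\Qb$ first. Following the strategy of Bogomolov--Hassett--Tschinkel \cite{BHT} and Li--Liedtke \cite{LL} for $K3$ surfaces, we reduce $X$ modulo a prime where the Picard number jumps. Such primes exist by \cite{SSTT,Tay}. For $\rho(X)\geq2$ we build on the reduction a tree of rational curves of class $mH$, in which no node cuts off a class coming from $X$. Any lift of this tree to $X$ is irreducible.

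The difficulty is that the reduction may be supersingular, as it always is when $\rho(X)$ is maximal. Rational curves can then move in families of excess dimension, and need not lift. Proposition \ref{prop:tame} excludes this for trees of any size whose singularities are small compared with $p$. The proof does not use the results of \cite{BMP}.

For the Torelli theorem and monodromy we refer to \cite{Mar11,BL}. Throughout, $\dim X=2n$, the symplectic form is $\sigma$, and stable maps have genus zero.

\section{Classes of ruling curves}

This section is devoted to Theorem \ref{thm:classes}. We use the following standard facts on a complex IHS manifold; see \cite[\S4]{AV15}, \cite[\S3]{CMP}, \cite[Theorem 1.3]{Voi} and \cite[Corollary 6.3]{Ber}.

\begin{itemize}
\item[(F1)] Let $D$ be a ruled divisor. An open subset of its normalization is a smooth proper $\PP^1$-fibration. The fibres, called \emph{ruling curves}, form the only family of rational curves covering $D$. Their class $\gamma$ is a positive multiple of $[D]$, and $\gamma\cdot D\geq-2$. As $q(\gamma)q(D)=(\gamma\cdot D)^2$, this gives $q(\gamma)\geq-4$.
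\item[(F2)] If an irreducible family of stable maps sweeps out a divisor, every non-constant component of its general member maps onto a general ruling curve of some ruled divisor. In particular, a point where a general ruling curve of $D$ meets another ruled divisor $D'$ lies on a general ruling curve of $D'$.
\item[(F3)] A general ruling curve deforms along the Hodge locus of its class, in a family of relative dimension $2n-2$ sweeping out divisors. So does the union of two general ruling curves of distinct divisors, glued at a point.
\end{itemize}

Let $\fM$ be the component in Theorem \ref{thm:classes}, $\Lambda$ its lattice and $\Gamma\subset O(\Lambda)$ its monodromy group, which has finite index. Then $S\subset\Lambda^\vee$ is $\Gamma$-invariant. For $s\in S$, let $\fM_s\subset\fM$ be the locus where $s$ has type $(1,1)$ and is positive on some K\"ahler class. It is connected by the Torelli theorem. Since relative spaces of stable maps are proper, (F3) gives:

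\begin{itemize}
\item[(F4)] There is $\kappa(s)\in\Q_{>0}$, depending only on $\Gamma s$, such that a general member of $\fM_s$ contains a divisor of class $\kappa(s)s$ ruled by curves of class $s$. By specialization, every member carries an effective $(2n-2)$-cycle of stable maps of class $s$, whose universal curve pushes forward to a divisor of class $\kappa(s)s$.
\end{itemize}

\begin{lemma}\label{lem:nonempty}
The set $S$ is not empty.
\end{lemma}
\begin{proof}
For the known types, take a prime exceptional divisor. In general, $\Lambda$ is isotropic, and a nontrivial nef isotropic line bundle defines a Lagrangian fibration \cite[Theorem 1.2]{EM}. By \cite{Mat} some projective $X\in\fM$ thus has a Lagrangian fibration $f:X\to B$. Suppose that $X$ has no ruled divisor. A general singular fibre is uniruled unless its reduction is smooth \cite[Theorem 1.3]{HO}. So, off a subset of codimension two in $B$, the map $f$ has the local form $(z_1,\dots,z_{n-1},w^m)$. There the saturation $\mathcal F$ of $f^*\Omega_B$ in $\Omega_X$ is a Lagrangian subbundle, and $\mathcal F/f^*\Omega_B$ is filtered by powers of the normal bundles of the divisors of multiple fibres. Hence $\mathrm{ch}_2(X)=2\,\mathrm{ch}_2(\mathcal F)$ is numerically trivial on the preimage of a general complete intersection curve. But the Fujiki relation for $c_2$ gives $c_2(X)(f^*h_B)^{n-1}h^{n-1}>0$ for ample classes $h_B$ and $h$.
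\end{proof}

Call $s\in S$ \emph{indecomposable} if it is not a sum of two or more elements of $S\cap\Q_{>0}s$. The indecomposable classes generate $L$.

\begin{lemma}\label{lem:glue}
Let $s_1,s_2\in S$, each indecomposable or of positive square, and let $J>0$. Suppose that $x_i\in\Gamma s_i$ span a lattice of index at most $J$ in its saturation in $\Lambda^\vee$. If $Q=q(x_1,x_2)$ is large enough in terms of $s_1,s_2,J$, then $x_1+x_2\in S$.
\end{lemma}
\begin{proof}
Choose a very general $X\in\fM$ with $\NS(X)_\Q=\Q x_1+\Q x_2$ on which $h=x_1+x_2$ is nef. For $\gamma=yx_1+zx_2\in\Lambda^\vee$, the denominators of $y,z$ are bounded. For $u=x_1+\tau x_2$ we have
\begin{equation}\label{eq:gram}
q(\gamma,u)^2-q(\gamma)q(u)=\bigl(Q^2-q(x_1)q(x_2)\bigr)(y\tau-z)^2.
\end{equation}
Suppose that $\gamma\neq0$ is orthogonal to $u$, where either $\tau=1$, or $q(x_1)>0$ and $0\leq\tau\leq1$. Then $yz<0$, and \eqref{eq:gram} gives $q(\gamma)\leq-cQ$ with $c>0$ fixed. The walls of the nef cone are orthogonal to integral classes of bounded square \cite{AV20}. So $h$ is ample, and so is $x_i$ if $q(x_i)>0$.

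We claim that each $x_i$ is the class of a ruling curve on $X$. If $q(x_i)>0$, this holds on a Zariski open subset of the polarized moduli space, by (F4). Its complement contains finitely many divisors, while $X$ is very general on a Noether--Lefschetz divisor of large discriminant.

Suppose instead that $x_i$ is indecomposable. By (F4) and (F2) it is a sum of classes $\gamma=yx_1+zx_2$ of ruling curves on $X$. They satisfy $0<q(\gamma,h)\leq Q+O(1)$ and $q(\gamma)\geq-4$. By \eqref{eq:gram}, $y-z$ is bounded, hence so are $y$ and $z$. Then $q(\gamma)=2yzQ+O(1)$ forces $y,z\geq0$. So all the summands are proportional to $x_i$, and there is only one.

As $Q>0$, the two rulings meet. By (F2) and (F3), a union of two ruling curves deforms along the Hodge locus of $h$. It becomes irreducible there, since $x_1$ does not remain a Hodge class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classes}]
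By Lemma \ref{lem:nonempty} and $\Gamma$-invariance, $L$ has full rank. Rescale $q$ in this proof so that $L$ is even. The group $\Spin(L_\Q)$ is isotropic, of real rank at least two, so its arithmetic subgroups are congruence subgroups \cite{Rag,PR}. Hence there are an even integer $N$ and compact open subgroups $K_\ell\subset\Spin(L_{\Q_\ell})$ preserving $L_\ell$, such that the rational points of $\prod K_\ell$ map into $\Gamma$. For $\ell\nmid N$ we may assume that $L_\ell$ is unimodular and $K_\ell=\Spin(L_\ell)$. Then $L_\ell$ contains two orthogonal hyperbolic planes, and $K_\ell$ is transitive on primitive vectors of given square.

The group $\Spin(L_\Q)$ is transitive on nonzero vectors of given square, and the stabilizers satisfy strong approximation. So two vectors in the same $K_\ell$-orbit for all $\ell$ are in the same $\Gamma$-orbit.

Let $L'$ be the set of vectors primitive in $L_\ell$ for all $\ell\nmid N$. Let $S_0$ consist of the classes in $S\cap L'$ which are indecomposable or of positive square. Enlarge $N$ so that $S_0$ generates $L$, and put $L_N=\prod_{\ell\mid N}L_\ell$.

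\begin{claim}
Let $u_1,u_2\in L_N$ be linearly independent in each factor. There are neighbourhoods $O_i$ of $u_i$ and $O$ of $u_1+u_2$ such that, if there exist $s_i\in S_0\cap O_i$, then every $a\in L'\cap O$ of large enough square lies in $S_0$.
\end{claim}
The map $(g_1,g_2)\mapsto g_1u_1+g_2u_2$ is a submersion at the identity. So, for suitable neighbourhoods and every $\ell\mid N$, we can write $a=x_{1,\ell}+x_{2,\ell}$ with $x_{i,\ell}\in K_\ell s_i$, the pair staying in a compact set of independent pairs. Put $2Q=q(a)-q(s_1)-q(s_2)$. For $\ell\nmid N$, the lattice $L_\ell$ contains a pair of vectors, independent modulo $\ell$, with squares $q(s_1),q(s_2)$ and product $Q$. Moving its sum to $a$ by $K_\ell$, we get a decomposition at $\ell$ too.

Decompositions of $a$ with these products form a smooth affine quadric in $a^\perp$, which is indefinite of rank at least four. By the Hasse principle and strong approximation for $\Spin(a^\perp)$, there is a rational decomposition $a=x_1+x_2$ with all the local properties above. Thus $x_i\in\Gamma s_i$, and their span has bounded index in its saturation. Lemma \ref{lem:glue} proves the Claim.

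Any two elements of $S_0$ become independent after moving one of them by an element of $\Gamma$ which is $N$-adically close to $1$. So, by the Claim, the closure of $S_0$ in $L_N$ is a closed subsemigroup of a compact group. It is therefore a subgroup, and equals $L_N$. Every element of $L_N$ is a sum $u_1+u_2$ as in the Claim, and we conclude by compactness.
\end{proof}

\section{Reduction modulo $p$}

From here to the end of Section \ref{s:app}, $X$ is defined over $\Qb$ and $b=b_2(X)\geq5$. Put $\rho=\rho(X)$, $T=\NS(X)^\perp$ and $L(X)=L\cap\NS(X)_\Q$. Replace $H$ by a multiple lying in $L(X)$. Choose a very ample $H_0\in L(X)$, not proportional to $H$ if $\rho\geq2$, and use it to measure degrees. Fix $N$ with $L[1/N]=\Lambda[1/N]=\Lambda^\vee[1/N]$.

Realize $(X,H_0)$ as a fibre of a locally universal polarized family, over a smooth geometrically connected variety $F$ over a large number field, and spread it out. Let $\fp$ be a prime of residue characteristic $p$. We always take $p$ large, and implied constants do not depend on $\fp$. Let $Y$ be the reduction of $X$ over $k=\overline{\mathbb F}_p$; it carries a symplectic form $\sigma$. Let $A\cong W(k)[[s_1,\dots,s_{b-3}]]$ be the completed strict local ring of the base at $Y$. A \emph{lift} of $Y$ is a geometric fibre over a point of $\Spec A$ of characteristic zero. We view lifts as complex manifolds, and identify the $\ell$-adic cohomology of all fibres over $\Spec A$.

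Subvarieties of $Y$ and stable maps to $Y$ may be defined over a large algebraically closed extension of $k$. The word \emph{generic} refers to generic points of varieties over $k$.

\begin{lemma}\label{lem:spread}
For large $p$ the following hold.
\begin{itemize}
\item[(a)] Every Tate class in $H^2(Y,\Q_\ell(1))$ lies in $\NS(Y)_{\Q_\ell}$. In particular, curve classes lie in $\NS(Y)_\Q$.
\item[(b)] On the geometric generic fibres over $A$ and over $A/p$, all classes of curves and divisors are proportional to $H_0$.
\item[(c)] Fix $d$ independently of $\fp$. If $Z\subset Y$ is a curve or a $\sigma$-isotropic integral surface, of degree at most $d$, then $T_{\Q_\ell}\cup[Z]=0$.
\end{itemize}
\end{lemma}
\begin{proof}
Item (a) is \cite[Theorem B]{HYZ}: the Tate conjecture for divisors holds for the fibres of large characteristic in a family with $h^{2,0}=1$ and nonzero Kodaira--Spencer map.

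For (b) we argue as in that paper. The monodromy of $F_\C$ has finite index in $O(H_0^\perp)$. For large $p$ the base has a relative normal crossing compactification, so the geometric monodromy is the same in characteristic $p$, by tame specialization \cite[XIII]{SGA}. An algebraic class on a geometric generic fibre has finite orbit.

The subvarieties in (c) form finitely many flat families, on each of which isotropy is constant. For large $p$, each family that occurs has a member in $X$. For that member, $T$ restricts to zero on a resolution, because $\sigma$ does.
\end{proof}

Let $L(Y)$ be the lattice of classes in $\NS(Y)[1/N]$ which lie in $L\otimes\Z_\ell$ for all $\ell\mid N$. For every lift $X'$ we have $L(X')\subset L(Y)$.

\begin{lemma}\label{lem:liftclass}
Let $\gamma\in L(Y)\setminus\Q H_0$. Then $\gamma\in L(X')$ for some lift $X'$. We may require either that $\rho(X')=2$, or that $X'$ be defined over a finite extension of $W(k)$.
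\end{lemma}
\begin{proof}
A line bundle of class $N^j\gamma$ extends over a closed subscheme of $\Spec A$ defined by one equation, since $h^2(\sO_Y)=1$. By Lemma \ref{lem:spread}(b) this equation is not divisible by $p$. Take the generic point of a component, or of a horizontal curve in it.
\end{proof}

For $\gamma\in\NS(Y)_\Q$, let $\nu(\gamma)$ be its projection to the orthogonal complement of $\NS(X)$. This complement is negative definite, and we write $|w|^2=-q(w)$ on it. We call $\gamma$ \emph{new} if $\nu(\gamma)\neq0$. If $\rho(Y)>\rho$, let $v$ be a shortest nonzero vector of $\nu(L(Y))$, and put
\[\lambda=|v|.\]
We call $Y$ \emph{supersingular} if $\rho(Y)=b$.

\begin{proposition}\label{prop:jump}
There are infinitely many $\fp$ with $\rho(Y)>\rho$. If $b-\rho$ is odd, there are infinitely many with $\rho<\rho(Y)<b$. Along these primes $\lambda\to\infty$, and $\lambda=O(\sqrt p)$ when $Y$ is supersingular.
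\end{proposition}
\begin{proof}
We use two theorems from \cite{SSTT}, extended to bad reduction in \cite[Theorem 1.1 and \S4]{Tay}. A $K3$ surface over a number field has infinitely many reductions of larger Picard number. A point over a number field of a GSpin Shimura variety of signature $(r,2)$, $r\geq3$, with no special endomorphism, acquires one modulo infinitely many primes.

If $T$ has rank at least five, it defines such a point. Otherwise $T_\Q$ is the transcendental space of a projective $K3$ surface. By \cite{And}, the Kuga--Satake variety of $X$ is defined over $\Qb$ and the Kuga--Satake correspondence is absolute Hodge. So the point, or the surface, is defined over a number field, over which its transcendental Galois representation is $T_{\Q_\ell}(1)$. This representation therefore contains a nonzero Tate class at infinitely many primes, and Lemma \ref{lem:spread}(a) applies.

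If $T$ has odd rank, Frobenius has an eigenvalue $\pm1$ on $T_{\Q_\ell}(1)$, so $\rho(Y)>\rho$ for all large $p$. If almost all reductions were supersingular, the Frobenius elements would have bounded order, and the Galois image would be finite by Chebotarev's theorem. This contradicts the Hodge--Tate decomposition.

Suppose that $\lambda$ is bounded for infinitely many $\fp$. Then there is $\gamma\in L(Y)$ of bounded positive degree with $\nu(\gamma)=v$ and $q(\gamma)\geq q_0$. It is primitive. By Lemma \ref{lem:liftclass}, Theorem \ref{thm:classes} and (F4), it is the class of a curve on a lift, hence on $Y$. This contradicts Lemma \ref{lem:spread}(c).

Let $Y$ be supersingular. For $\ell\neq p$ we have $\NS(Y)\otimes\Z_\ell=\Lambda\otimes\Z_\ell$. For large $p$, the group $H^2_{\rm cris}(Y)$ with the pairing $\int xyH_0^{2n-2}$ is a supersingular $K3$ crystal. Its Tate module is $\NS(Y)\otimes\Z_p$ \cite[II.5]{Ill}, and the discriminant group of this module is killed by $p$ \cite[\S3]{Ogus}. The discriminant of $\NS(X)$ is prime to $p$, so its complement in $\NS(Y)$ has rank $b-\rho$ and discriminant $O(p^{b-\rho})$. Minkowski's theorem gives $\lambda=O(\sqrt p)$.
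\end{proof}

From now on we only consider primes with $\rho(Y)>\rho$.

\section{Rigidity}

We now bound the deformations of stable maps inside $Y$. Call a stable map $f$ \emph{rigid} if, on every irreducible component of $\overline M_0(Y)$ through $f$, the image cycles form a family of dimension at most $2n-2$. The non-supersingular case is an $\ell$-adic form of Mumford's argument on zero-cycles.

\begin{proposition}\label{prop:finite}
Suppose that $Y$ is not supersingular. Consider an irreducible family of stable maps sweeping out a subset of codimension at most one. Then its image cycles form a family of dimension $2n-2$, and every non-constant component of its generic member sweeps out a divisor.
\end{proposition}
\begin{proof}
Choose $t\in H^2(Y,\Q_\ell(1))$ orthogonal to $\NS(Y)$, with $q(t)\neq0$. The Fujiki relation gives $\int_Yt^{2n}\neq0$, and $\int_Gt^{2n-2}H_0\neq0$ for every prime divisor $G$. After an alteration, the family is $\pi:\sC\to B$ with $B$ smooth and projective, and the components of its generic fibre are geometrically irreducible. Let $e:\sC\to Y$ be the evaluation. As $t$ vanishes on all curves, the Leray sequence gives $e^*t=\pi^*t_B$. We will cut $B$ by general hyperplanes.

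If $e$ were dominant, we could cut $B$ to dimension $2n-1$ keeping it dominant. Then $t_B^{2n}=0$ would give $t^{2n}=0$. So some component $\sC_1$ maps onto a divisor $G$. Cut $B$ to dimension $2n-2$. For a component $\sC_i$ with fibres of degree $d_i$,
\[\int_{\sC_i}e^*(t^{2n-2}H_0)=d_i\int_Bt_B^{2n-2}.\]
This is nonzero for $i=1$, hence whenever $d_i>0$, which proves the second assertion.

If the first assertion fails, cut $B$ instead to dimension $2n-1$, with generically finite map to the Chow variety. The class $\Theta=\pi_*e^*H_0^2$ is the pull-back of an ample class on the Chow variety. As $e$ is not dominant, $\int_Bt_B^{2n-2}\Theta=\int_\sC e^*(t^{2n-2}H_0^2)=0$. But if $\Phi$ is a general fibre of $\sC_1\to G$, then
\[d_1\int_Bt_B^{2n-2}\Theta=(\pi^*\Theta\cdot\Phi)\int_Gt^{2n-2}H_0\neq0.\qedhere\]
\end{proof}

No such $t$ exists in the supersingular case, and we use a local argument instead. A \emph{ruling} of a prime divisor $G\subset Y$ is a smooth proper $\PP^1$-fibration $G^\circ\to B$ on an open subset of its normalization. The pull-back of $\sigma$ comes from a $2$-form on $B$. This form is generically nondegenerate, since $\sigma$ has rank $2n-2$ on a hypersurface. By adjunction, the conductor of a reduced divisor $G'\supset G$ has degree $R\cdot G'+2$ on a generic ruling curve $R$ of $G$. We will use the following observation.

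\begin{itemize}
\item[$(*)$] A horizontal prime divisor $Z\subset G^\circ$ of degree less than $p$ over $B$ is generically \'etale over $B$. So $R$ is transverse to it, $\sigma^{n-1}|_Z\neq0$, and $Z\to Y$ is generically unramified.
\end{itemize}

Let $f:C\to Y$ be a stable map each of whose non-constant components covers a generic ruling curve of some ruling, with degree less than $p$. Let $z$ be a connected component of a fibre of $f$. Let $z_1,\dots,z_r$ be the points of the non-constant components lying in $z$, and let $d_i$ be the ramification index at $z_i$ over the ruling curve $R_i$. Each $z_i$ determines a local branch at $f(z)$ of the divisor ruled by $R_i$. Let $b_z$ be the number of distinct branches so obtained, $G_z$ the union of these divisors, and $c_z=\max_i(R_i\cdot G_z+2)$. We call $f$ \emph{tame} if, for every $z$,
\[3\,b_z\,c_z\sum_id_i<p,\]
and those $R_i$ which rule the same divisor belong to the same ruling.

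\begin{proposition}\label{prop:tame}
A tame stable map is rigid.
\end{proposition}

The proof is a logarithmic Riemann--Hurwitz count, of the kind used by Chen \cite{Che} for algebraic hyperbolicity.

\begin{proof}
We show that, in any deformation of $f$ over a discrete valuation ring, each non-constant component of the generic fibre still covers a curve of the same rulings. This suffices. Indeed, a generic ruling curve meets only finitely many curves of its own ruling, or of a ruling of another divisor, so one component determines the image cycle up to finitely many choices.

After a base change, pass to the closure of one component of the generic fibre. We obtain $\Phi:\sC\to Y$ with smooth generic fibre. We rename its special fibre $C$; it is a subtree of the original one. Suppose that $\Phi$ maps into a divisor $G$ ruled by a component of $C$. Then $\Phi$ lifts to the normalization of $G$. All non-constant components of $C$ rule $G$, so $C$ maps to a single fibre of $G^\circ\to B$. The generic fibre is then also contracted in $B$, as wanted.

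Suppose now that $\Phi$ maps into none of these divisors. Let $C'$ be a non-constant component of $C$, covering a ruling curve $R$ of $G$. Pull back an equation of $G$ by $\Phi$ and take its leading term along $C'$. This is a nonzero rational section of $f^*\sO(G)|_{C'}$. Since $\sO(G)|_R$ is $\omega_R$ twisted by the conductor, and $C'\to R$ is separable, it defines a nonzero rational $1$-form on $C'$. For $z$ as above, let $o_i$ be the order of this form at $z_i$.

\begin{claim}
We have $\sum_io_i\geq-2(r-1)$.
\end{claim}

If $C$ has $j$ non-constant components, the orders add up to $-2j$. As $C$ is a tree, the numbers $r-1$ add up to $j-1$. So the Claim gives a contradiction.

To prove the Claim, let $g$ be a reduced local equation of the union of the $b_z$ branches. Let $c_i$ be the order of the conductor of $\{g=0\}$ along $R_i$. The number $m$ of zeros of $\Phi^*g$ on the generic fibre which specialize to $z$, counted with multiplicity, is the sum of the orders at the $z_i$ of the leading terms of $\Phi^*g$. Omitting a branch changes these orders and the pulled-back conductor by the same amount. Hence
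\begin{equation}\label{eq:zeros}
m=\sum_i(o_i+1)+\sum_id_i(c_i-1).
\end{equation}
If $\{g=0\}$ is smooth, then $c_i=0$, and the Claim follows from $m\geq0$.

Otherwise $f(z)$ is a generic point of a subvariety of codimension two. The strict localization of $Y$ there is a regular surface germ. Since $c_z<p$, by $(*)$ the normalizations of the branches have the same residue field as this germ. So the minimal embedded resolution of $\{g=0\}$ blows up only rational points. Let $\widetilde G$ be the strict transform, $\widetilde G_i$ its branch corresponding to $z_i$, $E=\sum E_j$ the exceptional divisor and $K\geq0$ the relative canonical divisor. Write $\widetilde G+P$ for the total transform, and put $\Delta=\widetilde G+E$ and $M=P-K-E$. Then $K+\Delta\equiv-M$ on the $E_j$, and $M\cdot\widetilde G_i=c_i-1$.

The coefficients of $P$ are at most $6\delta\leq3b_zc_z$, where $\delta$ is the $\delta$-invariant of $g$. Indeed, each is at most $\sum\mu^2$, where $\mu$ runs through the multiplicities of the strict transform along a chain of centres. The terms with $\mu\geq2$ contribute at most $4\delta$. The number of terms with $\mu=1$ is at most $\operatorname{mult}(g)\leq2\delta$.

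After a base change, mark the distinct zeros counted by $m$. Take the minimal nodal model near $z$ on which $\Phi$ lifts to the resolution and the marked points specialize to distinct smooth points of the curve $C_z$ lying over $z$. Put $\beta=\Phi_*C_z$. For a divisor $D$ supported on $\Delta$, let $m(D)$ be the degree of its pull-back to the generic fibre. By the transversality in $(*)$, for exceptional $D$ we have
\[m(D)=D\cdot\beta+\sum_id_i\,D\cdot\widetilde G_i.\]
Since $m(E_j)\geq0$, the cycle $\beta-(\sum d_i)P$ has nonnegative degree on every $E_j$. By negative definiteness $\beta\leq(\sum d_i)P$. So all coefficients of $\beta$ are less than $p$.

Let $C''$ be a component of $C_z$ mapping onto $E_j$ with degree $a$. The map is separable, as $a<p$. If $E_j$ meets the rest of $\Delta$ in $s$ points, these have at least $a(s-2)+2$ preimages, by Riemann--Hurwitz. Each preimage is a node or a marked point. So the number of special points of $C''$, minus two, is at least $(K+\Delta)\cdot\Phi_*C''$. The same holds for contracted components, by minimality. Summing over the tree $C_z$,
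\[r-2+\#\{\text{marked points}\}\ \geq\ -M\cdot\beta\ =\ \sum_id_i(c_i-1)-m(M).\]
The number of marked points is at most $m(\Delta)=m-m(M)-m(K)\leq m-m(M)$. Hence $r-2+m\geq\sum d_i(c_i-1)$. By \eqref{eq:zeros}, this is the Claim.
\end{proof}

\section{Lifting and new ruling curves}

In this section we lift rigid stable maps, and use this to find integral curves on $Y$ in prescribed new classes.

\begin{lemma}\label{lem:lift}
Let $f$ be a stable map to $Y$, birational onto its image on each non-constant component, which passes through a generic point of a divisor. Suppose that $\overline M_0(Y)$ has dimension at most $2n-2$ at $f$, and that the class of $f$ is not proportional to $H_0$. Then $f$ is a specialization of a stable map to a lift $X'$, whose deformations sweep out a divisor of $X'$. If the class is $mH$ with $p\nmid m$, we can take $X'=X$.
\end{lemma}
\begin{proof}
By the hypotheses, $[f]$ is the generic point of a component of $\overline M_0(Y)$ of dimension $2n-2$. Let $\sO$ be the local ring at $[f]$ of an \'etale chart of the relative moduli stack over $A$. The expected relative dimension is $2n-3$, so $\dim\sO\geq\dim A-1$; apply \cite[II.1.7]{Kol} over the versal deformation of the source. Let $\sO'$ be an integral quotient of $\sO$ of the same dimension, and $\fq=\ker(A\to\sO')$. As $\sO'/\mathfrak m_A\sO'$ is Artinian, $\fq$ has height at most one. By Lemma \ref{lem:spread}(b), it has height one and does not contain $p$.

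Complete $p$ to a system of parameters $p,t_1,\dots,t_j$ of $A/\fq$. Then $\sO'/(t_1,\dots,t_j)$ has positive dimension and is Artinian modulo $p$, so it has a point of characteristic zero. This is the required stable map. The locus it sweeps out specializes to a set containing a divisor, so it contains a divisor.

Suppose that the class is $mH$ with $p\nmid m$. Then a multiple of $H$ prime to $p$ extends over $A/\fq$, hence so does $H$. For large $p$, the locus in $\Spec A$ where $H$ extends is a hypersurface smooth over $W(k)$, and it contains the section given by $X$. So this locus is $\Spec A/\fq$, and we can choose the $t_i$ to cut out that section.
\end{proof}

For the rest of this section let $\rho\geq2$. If $\rho=2$, assume that $n=1$ or that $Y$ is not supersingular. Fix a cone $U\subset\NS(X)_\R$, spanned by finitely many ample classes, with $H$ in its interior. Let $q_1$ be a constant if $\rho\geq3$, and let $q_1=\lambda^{2/3}$ if $\rho=2$. A class is \emph{admissible} if it has the form
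\[\alpha=a\pm v\in L(Y),\qquad a\in U,\qquad q_0\leq q(\alpha)\leq q_1.\]
Such a class is primitive, and its degree is of order $\lambda$.

\begin{proposition}\label{prop:new}
For large $p$, every admissible $\alpha$ is the class of an integral rational curve $R$, generic in a family which sweeps out a prime divisor $G$. If $Y$ is supersingular, this family is a ruling, and $G$ is a component of an effective divisor of class $\kappa\alpha$ with $\kappa=O(1)$.
\end{proposition}
\begin{proof}
\emph{Step 1: a family of stable maps of class $\alpha$.} Lift $\alpha$ over a finite extension of $W(k)$. By Theorem \ref{thm:classes} we may specialize the cycle of (F4) to $Y$. We obtain a family of class $\alpha$ sweeping out a divisor. If $Y$ is not supersingular, each non-constant component of its generic member sweeps out a divisor, by Proposition \ref{prop:finite}.

Let $Y$ be supersingular. Then $\kappa=\kappa(\alpha)$ takes finitely many values: either $n=1$ and $\kappa=1$, or $\alpha$ lies in one of finitely many $\Gamma$-orbits. So $\kappa\alpha$ is not divisible by $p$ in $\NS(Y)$. As $\deg\alpha<p$, the moduli stack is Deligne--Mumford, with automorphism groups of order prime to $p$. Hence, for some component of the specialized cycle, some component of the universal curve maps onto a divisor with degree prime to $p$, and thus separably.

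Work over a smooth variety \'etale over this component of the cycle. On each component of the universal curve, $\sigma$ is the pull-back of a $2$-form on the base. These forms agree, as one sees along the nodes, and so they all have rank $2n-2$. The non-constant components have degree less than $p$, so their evaluation maps have nonzero derivative along the fibres. Hence each of them sweeps out a divisor separably.

\emph{Step 2: a rigid new component.} A curve class $\gamma$ which is not new has $q(\gamma,\alpha)=q(\gamma,a)>0$. So the generic member of our family has a component whose image $R$ has a new class $\gamma$ with $q(\gamma,\alpha)\leq q(\alpha)$. Let $G$ be the divisor it sweeps out. We claim that the normalization map of $R$ is rigid. By Proposition \ref{prop:finite}, we may assume that $Y$ is supersingular.

Let $\sC\to B$ be the normalization of the family of distinct curves $R$. By Step 1 and L\"uroth's theorem it is generically a smooth $\PP^1$-fibration, and $e:\sC\to G$ is separable. Shrink $B$ so that the form induced by $\sigma$ is nondegenerate. The curves are tangent to the line field $\ker(\sigma|_G)$. Two smooth integral curves of a line field through one point have contact of order at least $p$, because the differential equation determines the Taylor coefficients of order less than $p$.

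Suppose that $e$ is not birational. Then through a general point of $R$ there is another curve $R'$ of the family, with contact at least $p$. Infinitely many of these curves lie on an irreducible surface $\Sigma\subset G$. It is isotropic, since its tangent planes contain $\ker(\sigma|_G)$. Put $d=\deg R=O(\sqrt p)$ and $j=\lfloor(p-1)/d\rfloor$. By B\'ezout's theorem, a hypersurface of degree $j$ containing $R$ contains every $R'$, hence $\Sigma$. The Hilbert functions therefore satisfy
\[\tfrac16\min(\deg\Sigma,j)\,j^2\leq h_\Sigma(j)\leq h_R(j)\leq jd+1\leq p,\]
where the first inequality follows by projecting $\Sigma$ birationally to $\PP^3$. So $\deg\Sigma$ is bounded. By Lemma \ref{lem:spread}(c), $\nu(\gamma)^2\cdot\Sigma=\nu(\gamma)H_0\cdot\Sigma=0$. By the Hodge index theorem $\nu(\gamma)$ is numerically trivial on $\Sigma$. This contradicts $\nu(\gamma)\cdot R'=q(\nu(\gamma))\neq0$.

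So $e$ is birational. The kernel of $de$ is vertical. A horizontal divisor contracted by $e$ would therefore lie in the ramification locus of the curves, which has degree at most $2d<p$ over $B$. It would be generically \'etale over $B$, and so could not be contracted. By Zariski's main theorem the family is a ruling. Finally, $G$ is a component of an effective divisor of class $\kappa\alpha$, and $R$ meets the other components properly. Thus $R\cdot G\leq\kappa q(\alpha)=o(p)$, and Proposition \ref{prop:tame} proves the claim.

\emph{Step 3: $\gamma=\alpha$.} By Lemma \ref{lem:lift}, $\gamma$ is the class of a ruling curve on a lift. So $q(\gamma)\geq-4$ and $\gamma\in L(Y)$, whence $|\nu(\gamma)|\geq\lambda$. Suppose that the effective class $\alpha-\gamma$ is nonzero. Since $a\in U$ has size of order $\lambda$, we have $q(\alpha-\gamma,a)\geq c\lambda$ with $c>0$ fixed. So $\gamma_0=\gamma-\nu(\gamma)$ satisfies $0<q(\gamma_0,a)\leq q(a)-c\lambda$. The Hodge index inequality gives $q(\gamma_0)\leq q(a)-c\lambda$. Then
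\[q(\gamma)\leq q(a)-c\lambda-\lambda^2=q(\alpha)-c\lambda<-4,\]
a contradiction.
\end{proof}

Given finitely many ruled divisors $D$ on $X$, for large $p$ their reductions $\overline D$ are prime, and their rulings reduce to rulings.

\begin{lemma}\label{lem:meet}
Fix a ruled divisor $D\subset X$, and let $R,G$ be as in Proposition \ref{prop:new}. For large $p$ we have $G\neq\overline D$, and each generic ruling curve of $\overline D$ meets a generic curve of the family of $R$.
\end{lemma}
\begin{proof}
Suppose that $G=\overline D$. If $Y$ is not supersingular, attaching a ruling curve of $\overline D$ at a varying point of $R$ contradicts Proposition \ref{prop:finite}. If $Y$ is supersingular, these two curves have contact at least $p$ and degrees $O(1)$ and $O(\sqrt p)$, which is impossible.

We have $0<R\cdot\overline D=q(a,D)=O(\lambda)$. It suffices to show that a point of $R\cap\overline D$ lies on a generic ruling curve of $\overline D$. If $Y$ is not supersingular, attach at this point a stable map from the closure of the ruling of $\overline D$, and apply Proposition \ref{prop:finite}. If $Y$ is supersingular, then by $(*)$ the point is generic in a subvariety $Z\subset\overline D$ of dimension $2n-2$ with $\sigma^{n-1}|_Z\neq0$. A divisor above $Z$ in the normalization of $\overline D$ has bounded degree over $Z$, so $\sigma^{n-1}$ does not vanish on it either. On a fixed resolution of $D$, the form $\sigma$ is pulled back from the base of the ruling. Hence this divisor dominates that base.
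\end{proof}

\section{Applications over $\Qb$}\label{s:app}

We now prove Theorem \ref{thm:general} for $X$ defined over $\Qb$, beginning with item (1).

\begin{proposition}\label{prop:infinite}
$X$ contains infinitely many ruled divisors.
\end{proposition}
\begin{proof}
A bounded multiple of $v$ lies in $L(Y)$. By Lemma \ref{lem:liftclass} there is a lift $X'$ with $\NS(X')_\Q=\Q H_0+\Q v$, and $\nu(L(X'))=\Z w$ with $|w|$ of order $\lambda$. Let $\alpha_\pm=x_\pm H_0\pm w\in L(X')$, with $x_\pm>0$ minimal such that $q(\alpha_\pm)\geq q_0$. These classes are primitive, and $x_\pm\sqrt{q(H_0)}=|w|+O(1)$. By Theorem \ref{thm:classes}, (F4) and (F2), each is a sum of classes of ruling curves. Some summand $\gamma_\pm$ has $\nu(\gamma_\pm)=\pm jw$ with $j\geq1$, and $q(\gamma_\pm)\geq-4$ forces $j=1$. As $q(\gamma_+,\gamma_-)>0$, we can glue two such ruling curves $R_+,R_-$. The class of $R_++R_-$ is proportional to $H_0$ and has degree $O(\lambda)$.

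Let $\Xi$ be the intersection of $2n-1$ generic members of $|H_0|$ in our family. It is defined over the regular local ring $A^*$ obtained by adjoining their coefficients to $A$ and localizing at $\mathfrak m_A$. By (F3) and a dimension count, there is an irreducible closed subset $Z$ of the relative Chow variety over $A^*$ with the following properties. It is dominant and generically finite over $\Spec A^*$, its points are cycles of stable maps meeting $\Xi$, and it contains a cycle $R_++R_-$. So its closed fibre $Z_0$ contains a cycle with a new component.

Suppose that $X$ has only finitely many ruled divisors $D_i$. Consider a point of $Z$ over $X$. Since $\Xi$ is generic, this curve passes through a generic point of a divisor. By (F2) its components are generic ruling curves of the $D_i$. We claim that they specialize to generic ruling curves of the $\overline D_i$. This holds for a component meeting $\Xi$, since $\Xi$ is generic on $Y$ as well. It then propagates along the curve. Indeed, adjacent components are related by one of finitely many generically finite correspondences between the bases of the rulings, and these have good reduction for large $p$.

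Every stable map whose cycle is this specialization is rigid. If $Y$ is not supersingular, this follows from Proposition \ref{prop:finite}. Otherwise the map is tame, because $b_z$ and $c_z$ are bounded and $\sum d_i=O(\sqrt p)$. In a family of dimension $2n-2$ over $k$, only finitely many cycles meet $\Xi$. So the specialization is an isolated point of $Z_0$.

On the other hand, every connected component of $Z_0$ contains a specialization of a point over $X$. To see this, take the Stein factorization of the normalization of $Z$, and apply going-down over the normal ring $A^*$. Hence all points of $Z_0$ are such specializations. None of them has a new component, a contradiction.
\end{proof}

For $\rho=1$ this is also item (2). For $\rho\geq2$ we need two more lemmas. The first provides arbitrarily long chains.

\begin{lemma}\label{lem:chain}
There is a finite nonempty set $\sD$ of ruled divisors on $X$ such that, for each $D\in\sD$, two distinct points of a general ruling curve $\PP^1\to D$ map to other members of $\sD$.
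\end{lemma}
\begin{proof}
Consider the subfield of $\C(X)$ generated by the functions whose zeros and poles are ruled divisors. It is generated by finitely many of them, $u_1,\dots,u_j$. Let $J$ be a finite set of ruled divisors containing their zeros and poles, whose classes span those of all ruled divisors. Put $\varphi=(u_1,\dots,u_j)$. A ruled divisor $D\notin J$ is a zero of some function in this field, so it does not dominate the image of $\varphi$. With finitely many exceptions, it therefore contains a connected component of a fibre over the smooth locus of a resolution of $\varphi$. Such components are not uniruled, since uniruledness is invariant under smooth deformation and $X$ is not uniruled. So, for all but finitely many $D$, some $u_i$ is non-constant on a general ruling curve. That curve then has two distinct points mapping to members of $J$.

By Proposition \ref{prop:infinite} there are two such divisors $D,D'\notin J$ which have positive product under $q$ with the same members of $J$. Let $\sD$ consist of $D$, $D'$, and those $E\in J$ whose general ruling curve has at least two points over $D\cup D'$. Suppose that a general ruling curve of $D$ meets $E\in J\setminus\sD$ at $x$. By (F2), $x$ lies on a general ruling curve of $E$. This curve meets $D'$ and has only one point over $D\cup D'$, so $x\in D'$. The same argument applies with $D$ and $D'$ exchanged. Thus $\sD$ has the required property.
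\end{proof}

\begin{lemma}\label{lem:enough}
Let $\rho\geq2$. There is a conical neighbourhood $U'$ of $H$ in $\NS(X)_\R$, and a choice of $q_1$ if $\rho\geq3$, such that the following holds for large $p$. The group generated by the admissible classes contains $L(X)$, and the cone they span in $\NS(X)_\R\oplus\R v$ contains $U'$ in its interior.
\end{lemma}
\begin{proof}
Put $V=\NS(X)_\Q$. The set of $a\in V$ with $a\pm v\in L(Y)$ contains a coset of $L(X)$, and there are finitely many possibilities for this coset. It suffices to prove two statements.
\begin{itemize}
\item[(i)] There are admissible classes with $a$ in any fixed open subcone of $U$, and in any subcoset modulo a fixed sublattice of finite index.
\item[(ii)] The differences of admissible classes generate a sublattice of $L(X)$ of bounded index, or a larger group.
\end{itemize}

Let $\rho=2$. Take $h\in L(X)$ in the subcone and write $a=xh+w$ with $w\perp h$. Within the coset, first choose $x$ with $0\leq x^2q(h)-\lambda^2-q_1/2=O(\lambda)$. Then choose $w=O(\sqrt\lambda)$ with $q(a)-\lambda^2=q_1/2+O(\sqrt\lambda)$. This proves (i). Adding a bounded vector of $L(X)\cap h^\perp$ preserves admissibility, and two choices of $h$ give (ii).

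Let $\rho\geq3$. For (i), we must show that the values of $q$ on the intersection of a lattice coset with an open subcone have bounded gaps. Choose $a_0$ in this intersection, restrict to a three-dimensional subspace $V'\ni a_0$, and rescale so that $q(a_0)=1$. Let $M\ni a_0$ be a lattice in $V'$, and $d$ a sufficiently divisible integer, so that $a_0+dM$ lies in the coset.

There are a lattice $M'\subset V'$ and a compact set $\Omega\subset V'_\R$ such that every large $m\equiv1\bmod d^2$ equals $q(x)$ for some $x\in M'\cap\sqrt m\,\Omega$. If $V'$ is anisotropic, this holds because $m$ is represented by one of the finitely many classes in the genus of $M$, and arithmetic subgroups of $\SO(V')$ are cocompact. If $V'$ is isotropic, write $q=x_1x_2-cx_3^2$ with $c$ a positive integer. We may assume that $d$ has an odd prime factor $\ell$ modulo which $-c$ is a nonzero square. Take for $x_1$ a power of $\ell$ of order $\sqrt m$, and solve $cx_3^2\equiv-m\bmod x_1$ with $|x_3|\leq x_1$.

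Now $m$ has a square root congruent to $1$ modulo $d$ in $\prod_{\ell\mid d}\Z_\ell$. The points $x/\sqrt m$ lie in a compact subset of the quadric $q=1$ over $\R\times\prod_{\ell\mid d}\Q_\ell$. By weak approximation, finitely many $g\in\SO(V')$ suffice to move each of them close to $a_0$. Let $e\equiv1\bmod d$ be a positive integer clearing the denominators of the $gM'$, relative to $M$, away from $d$. Then $egx$ lies in the coset and in the cone, and has square $e^2m$. This proves (i).

For (ii), choose $g_1,\dots,g_j\in\SO(V)$ such that the $g_i-1$ span $\End(V)$. By weak approximation we may take them close to $1$ over $\R$ and at the primes where the coset is nontrivial. Suppose that $a+v$ is admissible, with $a$ close to the ray of $H$ and divisible by the denominators of the $g_i$. Then all $g_ia+v$ are admissible. The differences $(g_i-1)a$ generate a group containing a fixed multiple of $\End(L(X))\,a$. By the argument for (i) there are two such vectors $a$ whose squares differ by a bounded nonzero amount. Their divisibilities have bounded greatest common divisor, and (ii) follows.
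\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}, item (2), over $\Qb$]
We may assume that $\rho\geq2$. Take a large prime as in Proposition \ref{prop:jump}. If $\rho=2$ and $n\geq2$, then $b$ is odd, and we take $Y$ non-supersingular.

Lemma \ref{lem:chain} and (F2), for the finite set $\sD$, remain true on $Y$. So for every $r$ there is a chain $R_0\cup R_1\cup\dots\cup R_{2r}$ of generic ruling curves of reductions of members of $\sD$, in which consecutive curves rule different divisors and the two nodes on a curve are distinct. By Proposition \ref{prop:new} and Lemma \ref{lem:meet}, a curve of any admissible class can be attached to any $R_i$.

Attach such a curve with $\nu=v$ to $R_0$, and one with $\nu=-v$ to $R_{2r}$. If an attaching point is the node on $R_0$ or $R_{2r}$, delete that end component and attach the curve to its neighbour instead. The resulting chain has a class $\beta$ with $\nu(\beta)=0$, of size $O(r+\lambda)$. By Lemma \ref{lem:enough}, $\beta$ and $H$ lie in the group generated by the admissible classes.

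Let $r$ be large in terms of $p$. Choose $m=O(r)$, prime to $p$, such that $mH-\beta$ lies in a fixed closed subcone of $U'$ and has degree at least $r$. A finitely generated semigroup contains all elements of its group which lie deep enough inside its cone. So $mH-\beta$ is a sum of admissible classes. There are $O(r/\lambda)<r$ summands, half of them with $\nu=v$. Attach curves of these classes to $R_2,R_4,\dots$, one to each, placing those with $\nu=v$ first. When an attaching point is a node, insert a contracted component with three nodes. We obtain a stable map $f$ of class $mH$ such that
\begin{equation}\label{eq:nodes}
\text{every node of $f$ separates it into two parts with new classes.}
\end{equation}

The map $f$ is rigid. If $Y$ is not supersingular, this follows from Proposition \ref{prop:finite}. Otherwise $f$ is tame. Indeed, at most three components meet at any $z$, they rule distinct divisors, and at most one of them is new. Its divisor is a component of an effective divisor of class $\kappa\alpha$, so $c_z=O(\lambda)=O(\sqrt p)$.

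A deformation of $f$ with constant image cycle is trivial, because the non-constant components are birational onto their images, neighbouring ones have distinct images, and the contracted ones have three nodes. So $\overline M_0(Y)$ has dimension at most $2n-2$ at $f$. By Lemma \ref{lem:lift}, $f$ lifts to a stable map to $X$ whose deformations sweep out a divisor. Curves on $X$ do not have new classes, so by \eqref{eq:nodes} the lift has no node. Its image is thus a ruling curve with class proportional to $H$. By (F1), the divisor it rules is also proportional to $H$.

The specialization of this curve contains a curve of admissible class, so its degree is at least $c\lambda$ with $c>0$ fixed. Since $\lambda\to\infty$, we obtain infinitely many such divisors.
\end{proof}

\section{From $\Qb$ to $\C$}

It remains to treat manifolds which are not defined over $\Qb$.

\begin{proof}[End of the proof of Theorem \ref{thm:general}]
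Let $(X,H)$ be polarized, with $X$ not defined over $\Qb$. It is a geometric generic fibre of a non-isotrivial polarized family over a variety over $\Qb$. This family has a fibre $X_0$ over $\Qb$ with $\rho(X_0)\neq2$. If $\rho(X)=1$, take a fibre with the same Picard number \cite[Theorem 1.1]{MPo}. If $\rho(X)\geq2$, some complex fibre has larger Picard number \cite{Ogu}, and we specialize it to $\Qb$. By Section \ref{s:app}, $X_0$ has ruling curves of unbounded degree with classes proportional to $H$. By (F3) they deform to $X$, where they remain integral and rule divisors. This proves both items for $X$.
\end{proof}

\end{document}
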